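\documentclass{amsart}
\usepackage{amssymb}

\def\Z{\mathbb Z}\def\Q{\mathbb Q}\def\C{\mathbb C}\def\R{\mathbb R}
\def\F{\mathbb F}\def\PP{\mathbb P}
\def\Fbar{\overline{\mathbb F}_p}
\def\oo{\otimes}
\def\cC{\mathcal C}\def\cL{\mathcal L}\def\cS{\mathcal S}
\def\cV{\mathcal V}\def\cX{\mathcal X}
\def\nr{{\text{nr}}}
\def\Sym{\operatorname{Sym}}\def\Ext{\operatorname{Ext}}
\def\Pic{\operatorname{Pic}}\def\cl{\operatorname{cl}}
\def\Tr{\operatorname{Tr}}

\numberwithin{equation}{section}
\newtheorem{thm}[equation]{Theorem}
\newtheorem{cor}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lem}[equation]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[equation]{Definition}
\newtheorem{question}[equation]{Question}
\newtheorem{subrem}{Remark}[equation]

\begin{document}
\title{Steenrod squares and integral Tate classes on fourfolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

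\begin{abstract}
We show that the integral Tate conjecture fails for cycles of dimension two:
for every odd prime $p$, some smooth projective fourfold over $\Fbar$ has
a $2$-adic Tate class of degree~$4$ which is not algebraic. We also show
that the integral Hodge conjecture fails for hyperk\"ahler fourfolds.
In both cases the class is detected by comparing the \'etale operation
$Sq^2$ with its motivic counterpart.
\end{abstract}
\maketitle

Ever since the paper of Atiyah and Hirzebruch \cite{AH}, Steenrod operations
have been used to show that cohomology classes are not algebraic.
Over $\Fbar$ they give counterexamples to the integral Tate conjecture;
see \cite{CTS, PY, Ben}. The smallest one we know of in the literature is due to
Benoist \cite[Theorem 1.2]{Ben}; it has dimension~$5$ and concerns cycles of
dimension~$3$. On the other hand, the usual Tate conjecture implies the
integral one for divisors and, by a theorem of Schoen \cite{Schoen},
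for cycles of dimension~$1$. This leaves open the case of cycles of
dimension~$2$, and in particular the case of fourfolds; Benoist points out
in \cite[\S1.2.1]{Ben} that no counterexample of either kind was known.
We settle both cases, in every odd characteristic. The same argument
disproves the integral Hodge conjecture for hyperk\"ahler varieties.

Throughout, $X$ is a smooth connected projective variety over an algebraically
closed field $k$ with $1/2\in k$. We write $H^n(X,\Z_2)$ for its \'etale
cohomology, and display Tate twists only when a Frobenius is acting.
A class in $H^{2c}(X,\Z_2(c))$ is {\it algebraic} if it is in the image of
$CH^c(X)\oo\Z_2$. When $k=\Fbar$, it is a {\it Tate class} if it is fixed by
a power of the Frobenius of a model of $X$ over a finite field.
The ($2$-adic) integral Tate conjecture asserts that every Tate class is algebraic.

Our tool is the Steenrod square $Sq^2$. Guillou and Weibel \cite{GW} study
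Epstein's operations \cite{Epstein} on \'etale cohomology side by side with
the motivic operations, and use the comparison map to pass information from
one theory to the other. We need one fact from each side. The \'etale
operation $Sq^2$ is the squaring map on all of $H^2$, including the
transcendental part, and on algebraic classes it is computed by a motivic
operation with values in a Chow group. It was Benoist \cite[\S1.2.2]{Ben}
who saw that even operations can obstruct algebraicity in this way; his
examples of that kind start in dimension~$6$.
In Section \ref{sec:parity} we put the obstruction in a numerical form
suited to fourfolds: if $x$ is algebraic and $y\in H^2$ has degree zero on
every curve, then $\int xy^2$ is even.

The problem is to find a Hodge or Tate class violating this condition.
In Section \ref{sec:K32} we recall that a fourfold of $K3^{[2]}$ type has integral
classes $x$ for which $\int xy^2$ is odd. The main new point is in
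Section \ref{sec:odd}: such a class can be written as a polynomial in a
skew-adjoint operator $s$ on $H^2$, and the operators for which this can be
done form a nonempty $2$-adically open set. If $s$ is an endomorphism of
the Hodge structure, or a polynomial in Frobenius, then $x$ is a Hodge or
Tate class. Openness lets us arrange this by approximation, much as tori
are prescribed in \cite{PR} and Frobenius elements in \cite{Chav}.

In Section \ref{sec:Hodge} we treat the complex case. Theorem \ref{Hodge}
says that the integral Hodge conjecture fails in degree~$4$ for a dense set
of polarized fourfolds of $K3^{[2]}$ type, in every family of divisibility~$1$.
These fourfolds have Picard number one. In degree~$6$ the conjecture is
true for them, by Mongardi and Ottem \cite{MO}. It was known to fail for some
unirational fourfolds \cite{Schreieder}, Kummer varieties \cite{Diaz} and
abelian varieties \cite{EGFS}, but we know of no earlier hyperk\"ahler example.

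In Sections \ref{sec:Frobenius} and \ref{sec:Tate} we turn to $\Fbar$.
We use Chebotarev's theorem to find a K3 surface of degree~$2$ with a suitable
Frobenius, and take for $X$ the compactified Jacobian of its curves of
genus~$2$. The result is Theorem \ref{Tate}. The fourfold $X$ is simply connected,
with trivial canonical bundle and torsion-free $2$-adic cohomology. A multiple of our
Tate class is algebraic, so $H^3_\nr(X,\F_2)\ne0$. (For unramified cohomology
over finite fields, as opposed to $\Fbar$, see \cite{SS, SS2}.)

Section \ref{sec:questions} describes the limits of the method.
It only works at the prime~$2$, and so it says nothing when $p=2$.

\medskip
All of our examples, including those in characteristic $p$, have the
cohomology ring of one complex manifold, which we now describe.
The facts quoted here may be found in \cite{Beauville}, \cite{BNS} and \cite{Totaro}.
We write $U$ for the hyperbolic plane.

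\begin{defn}\label{def:K32}
A fourfold of {\it $K3^{[2]}$ type} is a compact K\"ahler manifold $X$
which is deformation equivalent to the Hilbert scheme $S^{[2]}$ of a K3 surface.
It is simply connected, with trivial canonical bundle and torsion-free cohomology.
The group $L=H^2(X,\Z)$ carries the even Beauville--Bogomolov form $(\ ,\ )$,
with $L\cong U^3\oplus E_8(-1)^2\oplus\langle-2\rangle$, and
\begin{equation}\label{eq:Fujiki}
\int_X abcd=(a,b)(c,d)+(a,c)(b,d)+(a,d)(b,c).
\end{equation}
We say that $\delta\in L$ is {\it radical} if $\delta\notin 2L$ and
$(\delta,L)\subseteq2\Z$. Any two radical classes are congruent modulo $2L$.
A primitive class has {\it divisibility} $2$ if it is radical, and
divisibility $1$ if it is not.
\end{defn}

For example, half of the exceptional divisor is a radical class on $S^{[2]}$.
It is algebraic. On our fourfolds no radical class will be algebraic,
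and this is necessary for the argument (Proposition \ref{limits}).

\section{A parity obstruction}\label{sec:parity}

We begin with the properties of \'etale Steenrod squares that we need.
We write $Sq_V^2:CH^c(X)/2\to CH^{c+1}(X)/2$ for the motivic operation on
Chow groups, due to Voevodsky and Brosnan, and $\cl$ for the cycle map.

\begin{thm}\label{Sq}
If $X$ has dimension $n$, the operations $Sq^i$ on $H^*(X,\F_2)$ satisfy:
\begin{enumerate}
\item the Cartan formula holds, $Sq^1$ is the Bockstein, and
$Sq^2y=y^2$ for $y\in H^2(X,\F_2)$;
\item $Sq^2(\cl z)=\cl(Sq_V^2z)$ for every $z\in CH^c(X)/2$;
\item $Sq^2w=c_1(X)\,w$ for every $w\in H^{2n-2}(X,\F_2)$.
\end{enumerate}
\end{thm}

\begin{proof}
For (1) and (2), see \cite[Theorem 1.1 and Remark 4.9.1]{GW} and \cite{BJ}.
All three statements are proven in \cite{Ben}: (1) is in \S2.2, (2) is
Theorem~1.1, and (3) is the Wu theorem of \S2.5 applied to the structure map of $X$.
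The class $\varpi$ which appears in those formulas is zero here, because $-1$ is
a square in $k$.
\end{proof}

We call $y\in H^2(X,\Z_2)$ {\it transcendental} if it has degree zero on
every curve in $X$.

\begin{prop}\label{parity}
Suppose that $X$ is a fourfold. If $x\in H^4(X,\Z_2)$ is algebraic and
$y\in H^2(X,\Z_2)$ is transcendental, then $\int_X xy^2\in2\Z_2$.
\end{prop}

\begin{proof}
We compute modulo $2$. Since $y$ lifts to $\Z_2$, we have $Sq^1y=0$.
Parts (1) and (3) of Theorem \ref{Sq} yield
\[
c_1(X)\,xy=Sq^2(xy)=Sq^2(x)\,y+xy^2.
\]
If $x=\cl(z)$, part (2) shows that $Sq^2(x)+c_1(X)x$ is the class of the
$1$-cycle $Sq_V^2z+c_1(X)z$. By hypothesis, $y$ has degree zero on this cycle.
\end{proof}

\begin{subrem}
Over $\C$, a class which is algebraic in $H^4(X,\Z)$ is algebraic in
$H^4(X,\Z_2)$, so Proposition \ref{parity} applies to it.
In this case the proposition amounts to Wu's formula $y^2\equiv K_Z\cdot y$
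on a resolution $Z$ of each surface in $X$.
\end{subrem}

The next lemma is the standard link with unramified cohomology.

\begin{lem}\label{unramified}
Suppose that $H^4(X,\Z_2)$ is torsion-free, and contains a non-algebraic class $x$
such that $2^Nx$ is algebraic for some $N$. Then $H^3_\nr(X,\F_2)\ne0$.
\end{lem}

\begin{proof}
Take $N\ge1$ minimal, and write $2^Nx=\cl(z)$ with $z\in CH^2(X)\oo\Z_2$.
If $z$ were divisible by $2$ then $2^{N-1}x$ would be algebraic. Hence $z$ is
a nonzero element in the kernel of $CH^2(X)/2\to H^4(X,\F_2)$.
By the Bloch--Ogus spectral sequence \cite{BO}, this kernel is a quotient of
$H^3_\nr(X,\F_2)$.
\end{proof}

\section{Fourfolds of $K3^{[2]}$ type}\label{sec:K32}

In this section $X$ is a fourfold of $K3^{[2]}$ type, $L=H^2(X,\Z)$ and
$\delta\in L$ is a radical class. The following lemma says that $Sq^2$ acts
on $L/2L$ as multiplication by $\delta$. It is well known
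(see \cite{QW}, \cite{BNS} and \cite{Totaro}); we include the short proof.

\begin{lem}\label{half}
For every $u\in L$, the class $u(u-\delta)$ is divisible by $2$ in $H^4(X,\Z)$.
\end{lem}

\begin{proof}
The assertion is invariant under deformation, and depends only on $\delta$
modulo $2L$. Thus we may assume that $X=S^{[2]}$, that $2\delta$ is the
exceptional divisor, and that $L=H^2(S,\Z)\oplus\Z\delta$.
Modulo $2$, the function $u\mapsto u(u-\delta)$ is additive and vanishes at
$\delta$. Since $H^2(S,\Z)$ is spanned by classes which become algebraic on
some deformation of $S$, we may also assume that $u=c_1(\cL)$ for a line bundle
$\cL$ on $S$.

Let $Y$ be the blow-up of $S\times S$ along the diagonal, $D$ its exceptional
divisor and $\pi:Y\to X$ the double cover. Write $\cL_i$ and $u_i$ for the
two pullbacks of $\cL$ and $u$ to $Y$. Then $\pi^*u=u_1+u_2$,
$\pi^*\delta=D$ and $\pi_*u_1=u$. The rank $2$ bundle $\pi_*\cL_1$ fits into
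an exact sequence
\[
0\to\cL_2(-D)\to\pi^*\pi_*\cL_1\to\cL_1\to0,
\]
so $u_1(u_2-D)=\pi^*c_2(\pi_*\cL_1)$. The projection formula now gives
\[
u(u-\delta)=\pi_*\bigl(u_1(u_1+u_2-D)\bigr)=\pi_*(u_1^2)+2c_2(\pi_*\cL_1).
\]
Finally, $u_1^2$ is divisible by $2$ because the intersection form of $S$ is even.
\end{proof}

Set $L_2=L\oo\Z_2$. Given $\theta\in\Sym^2(L\oo\Q_2)$, we write $[\theta]$ for its
image in $H^4(X,\Q_2)$ under the cup product. We regard $\Sym^2L_2$ as the
$\Z_2$-span of the products $ab$ with $a,b\in L_2$.

\begin{cor}\label{oddclass}
Let $u,y\in L_2$ and $\theta\in\frac12u(u-\delta)+\Sym^2L_2$.
Then $[\theta]$ lies in $H^4(X,\Z_2)$, and
\[
\int_X[\theta]\,y^2\equiv(u,y)\pmod 2.
\]
\end{cor}

\begin{proof}
The first assertion follows from Lemma \ref{half}. By \eqref{eq:Fujiki},
\[
\int_X ab\,y^2=(a,b)(y,y)+2(a,y)(b,y).
\]
This is even for all $a,b\in L_2$, so we may assume that $\theta=\frac12u(u-\delta)$.
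In that case the integral is $\frac12(u,u-\delta)(y,y)+(u,y)(u-\delta,y)$.
Since $(u,u-\delta)$, $(y,y)$ and $(\delta,y)$ are all even, it is congruent to
$(u,y)^2$, and hence to $(u,y)$.
\end{proof}

\section{Odd operators}\label{sec:odd}

This section is linear algebra. We fix a nondegenerate even lattice $V$
with an orthogonal decomposition
\begin{equation}\label{eq:V}
V=U\oplus U\oplus\Z\delta\oplus V',\qquad(\delta,\delta)=-2,\quad V'\ne0,
\end{equation}
and set $V_2=V\oo\Z_2$. If $K$ is a field of characteristic $0$, there is an
isomorphism $\theta\mapsto\hat\theta$ from $\Sym^2V_K$ onto the space of
self-adjoint endomorphisms of $V_K$, given by
\[
\widehat{ab}\,(y)=(a,y)\,b+(b,y)\,a.
\]
It commutes with the action of the orthogonal group. If $s$ is skew-adjoint
and $\phi$ is a polynomial then $\phi(s^2)$ is self-adjoint, so it equals
$\hat\theta$ for a unique $\theta$.

\begin{defn}\label{def:odd}
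A skew-adjoint endomorphism $s$ of $V_{\Q_2}$ is {\it odd} if there are
elements $u,y\in V_2$ and a polynomial $\phi\in\Q_2[t]$ such that:
\begin{enumerate}
\item $\phi(s^2)=\hat\theta$, where $\theta\in\frac12u(u-\delta)+\Sym^2V_2$;
\item $y$ lies in $s(V_{\Q_2})$, and $(u,y)$ is a unit of $\Z_2$.
\end{enumerate}
\end{defn}

\begin{lem}\label{open}
The odd operators form an open subset of $\mathfrak{so}(V_{\Q_2})$, stable under
multiplication by $\Q_2^\times$. The polynomial $\phi$ may always be chosen in $\Q[t]$.
If $V'$ is unimodular, this subset is also stable under conjugation by $O(V_2)$.
\end{lem}

\begin{proof}
Write $y=s(w)$, and fix $u$ and $w$. Since $\Sym^2V_2$ is open in
$\Sym^2V_{\Q_2}$ and $V_2$ is open in $V_{\Q_2}$, conditions (1) and (2)
persist when $s$ and the coefficients of $\phi$ are perturbed slightly,
with $s(w)$ in the role of $y$. If $s$ is multiplied by $c$, we replace
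$\phi(t)$ by $\phi(t/c^2)$.

If $V'$ is unimodular then $\delta$ spans the radical of $V_2/2V_2$, so
$g\delta\equiv\delta$ modulo $2V_2$ for every $g\in O(V_2)$. Thus $g$ carries
the coset in (1) for $u$ to the coset for $gu$.
\end{proof}

It is less clear that odd operators exist. The nonzero eigenvalues of $s$ come in
pairs $\pm\lambda$, so the corresponding eigenvalues of $\hat\theta$ must occur twice.
We achieve this by adding to $\frac12u(u-\delta)$ an element of $\Sym^2U$ with
the same characteristic polynomial.

\begin{prop}\label{exists}
There is an odd operator on $V_{\Q_2}$.
\end{prop}

\begin{proof}
We construct it over $\Q$. Let $e,e'$ and $f,f'$ be standard bases of the two
copies of $U$, so these vectors are isotropic and $(e,e')=(f,f')=1$. Set
\[
u=e+4e',\qquad u'=e-4e',\qquad y=e'=(u-u')/8.
\]
Then $(u,u)=8$, $(u',u')=-8$, $(u,u')=0$ and $(u,y)=1$.
Choose $z\in V'$ with $(z,z)\ne0$. Let $M\subset V_\Q$ be the span of
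$u,\delta,f,f'$, and let $P$ be the span of $u',z$. These subspaces are
nondegenerate and orthogonal to each other, and $y\in M\oplus P$. Consider
\[
\theta=\tfrac12u(u-\delta)+(f+f')(f+3f').
\]
The operator $\hat\theta$ vanishes on $M^\perp$, and on $M$ it is given by
\[
u\mapsto8u-4\delta,\qquad\delta\mapsto u,\qquad
f\mapsto4f+6f',\qquad f'\mapsto2f+4f'.
\]
Both $2\times2$ blocks have characteristic polynomial $t^2-8t+4$, whose roots
are $4\pm2\sqrt3$. Thus $\hat\theta$ makes $M$ a plane over the field
$E=\Q(\hat\theta|_M)\cong\Q(\sqrt3)$, and the two blocks are orthogonal $E$-lines.
As $\hat\theta$ is self-adjoint, we may identify $M$ with $E^2$ so that the form is
\[
\bigl((v_1,v_2),(w_1,w_2)\bigr)=\Tr_{E/\Q}(a_1v_1w_1+a_2v_2w_2),
\qquad a_1,a_2\in E^\times.
\]
For $\lambda\in E^\times$, the operator
$s_M(v_1,v_2)=\lambda(a_2v_2,-a_1v_1)$ is skew-adjoint, and its square is
multiplication by $c=-\lambda^2a_1a_2$. For one of the values
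$\lambda=1$ and $\lambda=1+\sqrt3$ we have $c\notin\Q$; we fix this $\lambda$,
so that $E=\Q(c)$.

On $P$, define $s_P(u')=(u',u')z$ and $s_P(z)=-(z,z)u'$. This operator is
skew-adjoint, and its square is a nonzero rational number $c'$.
Let $s$ be $s_M$ on $M$, $s_P$ on $P$, and zero on $(M\oplus P)^\perp$.
The image of $s$ is $M\oplus P$, which contains $y$.
Since the minimal polynomial of $c$ is prime to $t(t-c')$, there is a
$\phi\in\Q[t]$ with $\phi(c)=\hat\theta|_M$ in $E$ and $\phi(c')=\phi(0)=0$.
Then $\phi(s^2)=\hat\theta$, so $s$ is odd.
\end{proof}

\section{Hodge classes}\label{sec:Hodge}

Let $X_0$ be a fourfold of $K3^{[2]}$ type, and $h$ a primitive ample class
of divisibility~$1$ with $(h,h)=2d$. By Eichler's criterion (see \cite[\S3]{GHS}), we may
identify $L=H^2(X_0,\Z)$ with $U^3\oplus E_8(-1)^2\oplus\Z\delta$ in such a way that
$h$ lies in the third copy of $U$. Then $\delta$ is radical, and
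\[
V=h^\perp=U\oplus U\oplus\Z\delta\oplus E_8(-1)^2\oplus\langle-2d\rangle
\]
is a lattice of rank $22$ of the form \eqref{eq:V}. By the local Torelli theorem
\cite{Beauville}, the small deformations of $(X_0,h)$ are parametrized by a
neighborhood of the period $[\sigma_0]$ of $X_0$ in
\[
\mathcal D=\{[\sigma]\in\PP(V_\C):(\sigma,\sigma)=0,\ (\sigma,\bar\sigma)>0\}.
\]

\begin{lem}\label{approx}
Every neighborhood of $[\sigma_0]$ in $\mathcal D$ contains an eigenline of
an operator $s\in\mathfrak{so}(V_\Q)$ which is odd, and whose characteristic
polynomial is irreducible over $\Q$.
\end{lem}

\begin{proof}
We impose an open condition on $s$ at each of three places.

At the real place, let $s_\infty$ be rotation through a right angle on the
positive plane spanned by the real and imaginary parts of $\sigma_0$, and zero
on its orthogonal complement. Then $\sigma_0$ is an eigenvector of $s_\infty$
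for a simple nonzero eigenvalue. Every $s\in\mathfrak{so}(V_\R)$ near
$s_\infty$ therefore has an eigenvector $\sigma$ near $\sigma_0$, with nonzero
eigenvalue. Since $(s\sigma,\sigma)=0$, this vector is isotropic, so
$[\sigma]\in\mathcal D$.

At the prime $2$ we ask that $s$ be odd. This is a nonempty open condition, by
Lemma \ref{open} and Proposition \ref{exists}.

Finally, choose a prime $\ell\nmid2d$ such that $-d$ is not a square modulo $\ell$.
Since $(-1)^{11}\det V=-4d$, the quadratic space $V/\ell V$ is not split.
Hence it is isometric to $\F_{\ell^{22}}$ with the form $\Tr(a\bar b)$, where the
bar denotes conjugation over $\F_{\ell^{11}}$ and the trace is to $\F_\ell$.
Let $\zeta$ be a square root of a generator of $\F_{\ell^{11}}^\times$.
Then $\bar\zeta=-\zeta$ and $\F_\ell(\zeta)=\F_{\ell^{22}}$, so multiplication by
$\zeta$ is skew-adjoint with irreducible characteristic polynomial.
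We ask that $s$ belong to $\mathfrak{so}(V\oo\Z_\ell)$ and reduce to this operator.

By weak approximation in the vector space $\mathfrak{so}(V_\Q)$,
some rational $s$ satisfies all three conditions.
\end{proof}

\begin{thm}\label{Hodge}
Let $X_0$ be a fourfold of $K3^{[2]}$ type, and $h$ a primitive ample class of
divisibility $1$. There are arbitrarily small deformations $(X,h)$ of $(X_0,h)$
with $\Pic(X)=\Z h$ for which $H^4(X,\Z)$ contains a Hodge class $x$ that is not
algebraic. A positive multiple of $x$ is algebraic, and $H^3_\nr(X,\F_2)\ne0$.
\end{thm}

\begin{proof}
Take $s$ as in Lemma \ref{approx}, and let $(X,h)$ be the deformation whose
period is the eigenline $[\sigma]$. Since $s$ is real and skew-adjoint, it
preserves $\C\sigma$, $\C\bar\sigma$ and their orthogonal complement. That is, $s$ is an
endomorphism of the Hodge structure $V_\Q$. The Hodge classes in $V_\Q$ form a proper
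$s$-stable subspace, which is zero by irreducibility. Therefore $\Pic(X)=\Z h$.
Degree on a curve is a Hodge class in the dual of $V_\Q$, so it vanishes too,
and every element of $V_2$ is transcendental.

Let $u$, $y$, $\phi$ and $\theta$ be as in Definition \ref{def:odd}, with
$\phi\in\Q[t]$. Since $\hat\theta=\phi(s^2)$ is a Hodge endomorphism of $V_\Q$,
$[\theta]$ is a Hodge class in $H^4(X,\Q)$. By Corollary \ref{oddclass},
$[\theta]$ is $2$-integral and $\int_X[\theta]y^2$ is a unit.
Let $x$ be an odd multiple of $[\theta]$ which lies in $H^4(X,\Z)$.
By Proposition \ref{parity}, $x$ is not algebraic, even in $H^4(X,\Z_2)$.

To see that a multiple of $x$ is algebraic, we quote two theorems about projective
varieties of $K3^{[n]}$ type. They satisfy the Lefschetz standard conjecture
\cite{CM}, and every Hodge isometry of $H^2(X,\Q)$ is induced by an algebraic
correspondence \cite{Markman}. By the first theorem, the class in
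$H^2(X,\Q)^{\oo2}$ dual to the form $\int_Xh^2ab$ is algebraic on $X\times X$.
By \eqref{eq:Fujiki} this form is $2d\,(a,b)$ on $V$, and $V$ is orthogonal to $h$ for it.
Hence the class $\omega\in V_\Q\oo V_\Q$ dual to $(\ ,\ )$ is algebraic.
Now $g=(1+s)(1-s)^{-1}$ is a Hodge isometry of $V_\Q$, which we extend by $g(h)=h$,
and $\hat\theta$ is a rational polynomial in $g$ on $V_\Q$. By the second theorem,
$(\hat\theta\oo1)\omega$ is algebraic, and its restriction to the diagonal is $2[\theta]$.
The last assertion follows from Lemma \ref{unramified}.
\end{proof}

\begin{subrem}
As $(X_0,h)$ is arbitrary, these fourfolds are dense in each moduli space of
divisibility $1$, for the classical topology. For $d=1$ this is the moduli space
whose general member is a double EPW sextic.
\end{subrem}

\section{Frobenius on double planes}\label{sec:Frobenius}

We now fix an odd prime $p$. Let $B$ be the scheme over $\Z[1/2]$ of ternary
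sextic forms $F$ which define smooth plane curves. It is the complement in
$\mathbb A^{28}$ of the zero locus of the discriminant $\Delta$.
Over $B$ we have the family of K3 surfaces $w^2=F$, polarized by the pullback $h$
of a line; we have $h^2=2$. The orthogonal complement of $h$ in $H^2(-,\Z_2(1))$ is a lisse
sheaf $\cV$ on $B$, whose stalks are isometric to $V_2$ for the lattice
\begin{equation}\label{eq:Vdeg2}
V=U\oplus U\oplus\Z\delta\oplus E_8(-1)^2.
\end{equation}
This has the form \eqref{eq:V}, with $V'$ unimodular.

\begin{prop}\label{monodromy}
The monodromy group of $\cV$ on $B_{\Fbar}$ is open in $O(V_2)$.
\end{prop}

\begin{proof}
We first work over $\C$. The general polarized K3 surface of degree $2$ is a double plane,
so the period map of $B_\C$ is dominant, and the topological monodromy
group has finite index in $O(V)$; cf.\ \cite[\S6]{Deligne}. This group is
Zariski dense in the identity component of the orthogonal group. The Lie algebra of its
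closure in $O(V_2)$ is thus a nonzero ideal in the simple Lie algebra
$\mathfrak{so}(V_{\Q_2})$, so this closure is open.

To pass to characteristic $p$ we use a pencil. The reduction of $\Delta$ modulo
$p$ is geometrically irreducible; see \cite{Demazure} or \cite[\S2]{Saito}.
Hence a general line in $\mathbb A^{28}_{\Fbar}$ meets $\Delta=0$ in
$\deg\Delta$ distinct points. Lift it to a line $\Lambda$ over the Witt vectors $W(\Fbar)$.
The lifts are Zariski dense among all lines, so by Zariski's theorem we may choose
$\Lambda$ so that $\cV$ has the same monodromy on the geometric generic fiber of
$\Lambda\cap B$ as on $B_\C$.

By construction, $\Lambda\cap B$ is the complement in $\PP^1$ of a divisor which
is finite and \'etale over $W(\Fbar)$. The generic points of this divisor have
characteristic $0$, so $\cV$ is tamely ramified along it. By Grothendieck's
specialization theorem for the tame fundamental group \cite[XIII, \S2]{SGA1},
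$\cV$ has the same monodromy on the two geometric fibers of $\Lambda\cap B$.
Thus its monodromy group on $B_{\Fbar}$ contains an open subgroup of $O(V_2)$.
\end{proof}

Let $B^0\subset B$ be the locus where the restriction of $F$ to a line is never
a square (over an algebraic closure). Equivalently, every curve in the
linear system $|h|$ is geometrically integral. The squares form a closed subset of
codimension $3$ in the space of binary sextics, and the lines in $\PP^2$ form
a projective plane. Hence $B^0$ is open in $B$, and dense in every fiber.

\begin{cor}\label{Frobenius}
There is a finite field $\F_q$ of characteristic $p$ and a point of $B^0(\F_q)$
whose Frobenius $\gamma\in O(V_2)$ has the following properties:
$\gamma\equiv1\pmod4$, and the skew-adjoint operator $\gamma-\gamma^{-1}$ is odd.
\end{cor}

\begin{proof}
Let $\Sigma\subset O(V_2)$ be the set of all $\gamma$ with these two properties.
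By Lemma \ref{open}, it is open and stable under conjugation; in particular the
assertion does not depend on how the stalk of $\cV$ is identified with $V_2$.

Let $s$ be an odd operator (Proposition \ref{exists}), and set
$\gamma_N=\exp(2^Ns)$ for large $N$. Then $\gamma_N$ tends to $1$ in $O(V_2)$, and
$(\gamma_N-\gamma_N^{-1})/2^{N+1}$ tends to $s$. By Lemma \ref{open},
$\gamma_N\in\Sigma$ for all large $N$. By Proposition \ref{monodromy}, $\Sigma$
therefore meets the image of $\pi_1(B^0_{\F_p})$ in $O(V_2)$.
The Frobenius elements of closed points are dense in this image, by the
Chebotarev density theorem \cite{Serre}, so one of them lies in $\Sigma$.
\end{proof}

\section{Tate classes}\label{sec:Tate}

Fix a point of $B^0(\F_q)$, and lift its sextic form to $W=W(\F_q)$. This gives a
smooth family $\cS$ of K3 surfaces over $W$. We also fix an isomorphism between $\C$
and an algebraic closure of $W[1/p]$, and identify the primitive cohomology
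$h^\perp\subset H^2(\cS_\C,\Z)$ with the lattice $V$ of \eqref{eq:Vdeg2}.

The linear system $|h|$ is a family $\cC\to\PP^2_W$ of geometrically integral
curves of genus~$2$. Let $\cX\to\PP^2_W$ be its compactified Jacobian, which
parametrizes torsion-free sheaves of rank $1$ and Euler characteristic $2$ on these
curves. It exists and is projective by \cite{AK}.

\begin{lem}\label{Jacobian}
The scheme $\cX$ is smooth and projective over $W$, and $\cX_\C$ is a fourfold
of $K3^{[2]}$ type. There is an isometric embedding
$\vartheta:V\to L=H^2(\cX_\C,\Z)$, induced by an algebraic cycle with rational
coefficients on $(\cS\times\cX)_\C$, such that $\vartheta(\delta)$ is radical.
\end{lem}

\begin{proof}
The curves are integral and lie on smooth surfaces, so by \cite{AIK} the map
$\cX\to\PP^2_W$ is flat, with geometrically integral fibers of dimension $2$.
Hence $\cX$ is flat over $W$, and its geometric fibers are connected of pure
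dimension $4$. A point of such a fiber is a simple sheaf $\mathcal E$ on a K3
surface, with Mukai vector $v=(0,h,2)$. The curve is recovered from $\mathcal E$ as its
Fitting support, also in families, so the tangent space to the fiber embeds in
$\Ext^1(\mathcal E,\mathcal E)$. By Riemann--Roch and Serre duality, this space
has dimension $v^2+2=4$. Thus $\cX$ is smooth over $W$; cf.\ \cite{Mukai}.

Since all of the curves are integral, a pure sheaf with Mukai vector $v$ is
stable for every polarization, and $\cX_\C$ is the moduli space of stable sheaves
on $\cS_\C$ with this Mukai vector. The vector $v$ is primitive, with $v^2=2$.
By \cite[Theorem 8.1]{Yoshioka}, $\cX_\C$ has $K3^{[2]}$ type, and Mukai's
homomorphism, which is defined by the Chern character of a quasi-universal sheaf,
is an isometry from $v^\perp$ onto $L$. Now
\[
v^\perp=\{(r,a,m):a\cdot h=2r\}
\]
is the orthogonal sum of $V=\{(0,a,0):a\cdot h=0\}$ and the hyperbolic plane
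spanned by $(1,h,1)$ and $(0,0,1)$. We let $\vartheta$ be the restriction to $V$.
Since $\Z\delta$ is an orthogonal summand of $v^\perp$, its generator is radical.
\end{proof}

\begin{thm}\label{Tate}
For every odd prime $p$ there is a smooth projective fourfold $X$ over $\Fbar$
and a Tate class $x\in H^4(X,\Z_2(2))$ which is not algebraic.

The fourfold $X$ is simply connected, with trivial canonical bundle and
torsion-free $2$-adic cohomology. The class $2^Nx$ is algebraic for some $N$,
and $H^3_\nr(X,\F_2)\ne0$.
\end{thm}

\begin{proof}
We carry out the above construction for the point given by Corollary
\ref{Frobenius}, and set $S=\cS_{\Fbar}$ and $X=\cX_{\Fbar}$.
By smooth and proper base change, the $2$-adic cohomology rings of $S$ and $X$ are those of
$\cS_\C$ and $\cX_\C$. In particular they are torsion-free. The triviality of the
fundamental group and of the canonical bundle pass from $\cX_\C$ to $X$ by
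specialization. Specializing the cycle in Lemma \ref{Jacobian}, we see that
$\vartheta:V_2\to H^2(X,\Z_2(1))$ is induced by a cycle $\Gamma$ with rational
coefficients on $S\times X$.

Let $\gamma$ be the Frobenius, acting on $V_2\subset H^2(S,\Z_2(1))$. The operator
$s=\gamma-\gamma^{-1}$ is odd; let $u$, $y$, $\phi$ and $\theta$ be as in
Definition \ref{def:odd}. We set $x=[\vartheta(\theta)]$. By Corollary \ref{oddclass},
applied to $\cX_\C$, the class $x$ lies in $H^4(X,\Z_2(2))$ and
\begin{equation}\label{eq:unit}
\int_Xx\cdot\vartheta(y)^2\in\Z_2^\times.
\end{equation}

We claim that $x$ is a Tate class, and that $2^Nx$ is algebraic for some $N$.
The class $\omega\in V_{\Q_2}\oo V_{\Q_2}$ dual to the intersection form is that of
the cycle
\[
\Delta_S-(\text{pt}\times S)-(S\times\text{pt})-\tfrac12(h\times h)
\]
on $S\times S$, where $\Delta_S$ is the diagonal. The operator $\gamma$ is induced by a
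rational multiple of the graph of the Frobenius morphism of $S$, and
$\hat\theta=\phi(s^2)$ is a polynomial in $\gamma$ with coefficients in $\Q_2$.
Hence $(\hat\theta\oo1)\omega$ is a $\Q_2$-linear combination of cycle classes.
If we apply $\Gamma\times\Gamma$ and restrict to the diagonal of $X\times X$,
we obtain $2x$. Thus $2^Nx$ is algebraic for some $N$, and so it is fixed by a
power of Frobenius. As there is no torsion, the same is true of $x$.

Next, we claim that $\vartheta(y)$ is transcendental. Let $C$ be a curve in $X$.
The transpose of $\Gamma$ sends $C$ to a $\Q$-divisor on $S$. If $a\in V_{\Q_2}$ is the
orthogonal projection of its class, then $\vartheta(y)$ has degree $(a,y)$ on $C$.
The divisor is defined over a finite field, so $\gamma^ma=a$ for some $m\ge1$.
Since $\gamma\equiv1\pmod4$, we have $\gamma=\exp(\log\gamma)$, and
$m\log(\gamma)a=\log(\gamma^m)a=0$. Therefore $\gamma a=a$ and $s(a)=0$.
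Writing $y=s(w)$, we get $(a,y)=-(s(a),w)=0$, as claimed.

By \eqref{eq:unit} and Proposition \ref{parity}, $x$ is not algebraic.
The last assertion follows from Lemma \ref{unramified}.
\end{proof}

\begin{cor}
Let $p$ be an odd prime and $n\ge4$. There is a smooth projective variety of
dimension $n$ over $\Fbar$ on which the $2$-adic integral Tate conjecture fails
both for cycles of dimension $2$ and for cycles of codimension $2$.
\end{cor}

\begin{proof}
Take $X\times\PP^{n-4}$. The Tate class $x\times\text{pt}$ pushes forward to $x$,
and the Tate class $x\times\PP^{n-4}$ restricts to $x$ on $X\times\text{pt}$.
\end{proof}

\begin{subrem}
Corollary \ref{Frobenius} holds, with the same proof, for any dense open subset of
$B^0_{\F_p}$. Thus the sextics which yield counterexamples are Zariski dense.
\end{subrem}

\section{Limits of the method}\label{sec:questions}

The examples above are special in two ways: no radical class is algebraic,
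and $H^2$ has extra endomorphisms. We close by showing that both features are needed
for Proposition \ref{parity} to detect anything.

\begin{prop}\label{limits}
Let $X$ be a projective fourfold of $K3^{[2]}$ type, with transcendental lattice
$T\subset L$. Suppose that either some radical class $\delta$ is algebraic,
or that the only Hodge endomorphisms of $T_\Q$ are the scalars. Then $\int_Xxy^2$ is even for
every integral Hodge class $x\in H^4(X,\Z)$ and every $y\in T$.
\end{prop}

\begin{proof}
In the first case, Lemma \ref{half} gives $\int xy^2\equiv\int x\delta y\pmod2$.
This is zero, because $x\delta$ is a Hodge class and $y\in T$.

In the second case there is a $c\in\Q$ such that $\int xya=c\,(y,a)$ for all
$y\in T$ and $a\in L$. Since $T$ is primitive of rank at least $2$, its image in
$L/2L$ is not contained in the radical. Thus $(y,a)$ is odd for some $y$ and $a$,
and $c$ has odd denominator. Hence $\int xy^2=c\,(y,y)$ is even for all $y\in T$.
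\end{proof}

The first case includes Hilbert squares of projective K3 surfaces and all polarizations of
divisibility~$2$, such as the varieties of lines on cubic fourfolds.

\begin{question}
On a projective fourfold of $K3^{[2]}$ type, is an integral Hodge class $x$ of
degree~$4$ algebraic whenever $\int xy^2$ is even for every $y\in T$?
\end{question}

For an odd prime $\ell$, the operation $P^1$ has degree $2(\ell-1)\ge4$. On a class
dual to a cycle of dimension $2$ it is either zero or lands in the top degree,
where every class is algebraic. So our argument has no analogue at $\ell$,
and we do not know the answer to the following question.

\begin{question}
Does the $\ell$-adic integral Tate conjecture for cycles of dimension $2$
fail over $\Fbar$ for some odd prime $\ell\ne p$?
\end{question}

\end{document}
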